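\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rV}{\mathrm{V}}
\newcommand{\rX}{\mathrm{X}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\mre}{\mathrm{e}}
\newcommand{\mri}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
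\newcommand{\del}{\partial}
\newcommand{\vin}{v^{\mathrm{in}}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\DeclareMathOperator{\mdiv}{div}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[The Segr\'e-Silberberg effect]{The Segr\'e-Silberberg effect for a rigid ball interacting with plane Poiseuille flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article concerns a small, neutrally buoyant rigid ball moving freely in the three-dimensional Poiseuille flow between two parallel walls. The motion is governed by the full Navier-Stokes equations and Newton's laws. For small disturbances and all Reynolds numbers below the energy stability threshold, a unique global strong solution is constructed. The lateral migration law predicted by matched asymptotics is justified for all times, and the solution is shown to approach one of finitely many steady motions. For small Reynolds numbers, the motion along the midplane is unstable, and the ball settles strictly between the midplane and a wall. This proves the Segr\'e-Silberberg effect in a plane channel. The approach combines a monolithic formulation with lifting operators whose dependence on the radius is tracked.
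\end{abstract}

\maketitle

\section{Introduction}

In 1961, Segr\'e and Silberberg \cite{SS} observed that neutrally buoyant spheres carried by a laminar pipe flow cross the streamlines. They move away from both the wall and the axis and collect at an intermediate distance. The same happens between parallel plates, and the effect is the basis of inertial microfluidics, see the survey of Di Carlo \cite{DC}. Bretherton \cite{Br} showed that the reversibility of the Stokes equations rules out such a drift, so it must come from the nonlinear term.

In this work, we prove the effect for the fluid-rigid body interaction problem in the channel $\R^2\times(-1,1)$. For a ball of radius $\eps$ at height $h$ and Reynolds number $R$, formal asymptotics predict
\begin{equation}\label{eq:formal}
 h'\approx R\eps^3 f_R(h),
\end{equation}
where the \emph{lift function} $f_R$ is determined by a linear problem with a point singularity. Building on Cox and Brenner \cite{CB}, Ho and Leal \cite{HL} and Vasseur and Cox \cite{VC} obtained $f_0$ from the reciprocal theorem. Cox and Hsu \cite{CH} computed its behavior near a wall. Finite Reynolds numbers were treated by Schonberg and Hinch \cite{SH} and Asmolov \cite{As}, and higher order terms by Hood, Lee and Roper \cite{HLR}. These derivations are formal and quasi-steady, and the equilibria are found by numerical quadrature.

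The mathematical theory of rigid bodies in viscous fluids is well developed, see \cite{Ga02,TT,MT}, but little is known about lateral migration. Galdi and Heuveline \cite{GH} studied steady motions of a disk in a two-dimensional channel at first order in the Reynolds number, with numerically evaluated coefficients. Bonheure, Galdi and Gazzola \cite{BGG} and Bonheure, Hillairet, Patriarca and Sperone \cite{BHPS} considered equilibria and long-time behavior of a planar obstacle which cannot travel downstream and is subject to a restoring force. Results on the small body limit such as \cite{LT,HI,FRZ} show that the body is negligible on bounded time intervals, whereas \eqref{eq:formal} acts on times of order $(R\eps^3)^{-1}$. We are not aware of an earlier proof of \eqref{eq:formal}, or of the instability of the centered motion of a free ball.

Our starting point is the approach of Brandt, Hieber and Roy \cite{BHR} to a rigid body in a liquid crystal, see also \cite{MT}. There, the interface condition is kept in the domain of a single fluid-structure operator, and the body velocities are lifted by Stokes flows to remove the pressure from the surface integrals. Maximal regularity and exponential stability of this operator then give global solutions near the rest state. Two new difficulties arise here. The height of the ball is almost neutral, so there is no single equilibrium to linearize at. Moreover, the limit $\eps\to0$ is singular, and we have to determine the sign of a velocity of order $\eps^3$.

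The first main result, Theorem~\ref{thm:law}, asserts global strong well-posedness, the validity of \eqref{eq:formal} for all times, and convergence to a steady motion. It holds whenever the Poiseuille flow is energy stable. The second main result, Theorem~\ref{thm:SS}, is the Segr\'e-Silberberg effect for small $R$ and $\eps$, with no relation imposed between the two. We do not prove that there is only one equilibrium height on each side of the midplane, see Remark~\ref{rem:limits}.

Let us describe the procedure. For each height $h$, we solve the monolithic problem without its time derivative. The ball is force-free and torque-free in this quasi-steady state and has a small vertical velocity $F(h)$. Testing with the lifting of a unit vertical force turns $F(h)$ into a volume integral. This is the reciprocal theorem used in \cite{CB,HL}, and as in the formal theory, the most singular part of the integral vanishes by parity. The remainder is bounded and holomorphic in $h$, which gives $F/(R\eps^3)\to f_R$ together with derivatives. Energy estimates then show that, after a short transient, the distance of the solution from the quasi-steady state is controlled by $|F(h)|$ itself. Hence the error in \eqref{eq:formal} does not accumulate. The required signs of $f_R$ are obtained by hand from explicit formulas.

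The article is organized as follows. Section~\ref{sec:model} introduces the interaction problem. In Section~\ref{sec:lift}, we define the lift function and determine its sign near the midplane and near the walls. The main results are stated in Section~\ref{sec:main}. Section~\ref{sec:trafo} contains the transformation to a fixed domain and the fluid-structure operator, and Section~\ref{sec:steady} deals with the liftings and the quasi-steady states. The two theorems are proved in Sections~\ref{sec:global} and~\ref{sec:SS}.

\section{The fluid-rigid body interaction problem in Poiseuille flow}\label{sec:model}

Let $\Omega=\R^2\times(-1,1)$. We write $z=x_3$, and $\ell^\parallel=(\ell_1,\ell_2,0)$ for the horizontal part of a vector $\ell$. The Poiseuille flow has velocity $Ue_1$, where $U(z)=1-z^2$, and pressure $-2x_1$. A homogeneous ball $B$ of radius $\eps$ and center $X(t)$ has the same density as the fluid. Let $\D u$ be the symmetric gradient, $\Sigma(u,p)=2\D u-p\Id$ the stress tensor, and $n$ the unit normal pointing into the ball. The equations are
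\begin{equation}\label{eq:FSI}
\left\{
\begin{aligned}
 R(\del_tu+(u\cdot\nabla)u)&=\mdiv\Sigma(u,p),\quad \mdiv u=0 &&\text{in }\Omega\setminus\overline B,\\
 u=0\ \text{ on }\del\Omega,\qquad u&=\ell+\omega\times(x-X) &&\text{on }\del B,\\
 X'=\ell,\qquad \tfrac{4\pi}{3}\eps^3R\,\ell'&=-\int_{\del B}\Sigma(u,p)n\rd\Gamma,\\
 \tfrac{8\pi}{15}\eps^5R\,\omega'&=-\int_{\del B}(x-X)\times\Sigma(u,p)n\rd\Gamma.
\end{aligned}
\right.
\end{equation}
We extend $u$ by the rigid velocity into the ball and write $u=Ue_1+v$, $p=-2x_1+q$ and $h=X_3$. From now on, we use the coordinate $x-X^\parallel(t)$, while velocities are still measured relative to the walls. The ball is then $B_h=B(he_3,\eps)$, and the fluid domain is $\cF_h=\Omega\setminus\overline{B_h}$.

By $(\cdot,\cdot)$ and $\|\cdot\|$, we denote the scalar product and norm of $\rL^2(\Omega)$. Let $\rV$ be the closure in $\rH^1(\Omega)^3$ of the solenoidal fields in $\rC_c^\infty(\Omega)^3$. By Poincar\'e's inequality, $\|\nabla\cdot\|$ is an equivalent norm on $\rV$. We set
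\[
 \rV_h=\{\varphi\in\rV:\D\varphi=0\text{ in }B_h\},\qquad \langle\varphi\rangle=\frac1{|B_h|}\int_{B_h}\varphi\rd x,
\]
and we call $v\in\rV$ \emph{compatible with $h$} if $Ue_1+v$ is rigid in $B_h$. The initial conditions are $h(0)=h_0$ and $v(0)=\vin$, with $\vin$ compatible with $h_0$.

A \emph{strong solution} on $[0,T]$ is a solution of \eqref{eq:FSI} such that $|h|<1-\eps$, $\ell,\omega\in\rH^1(0,T)$,
\[
 v\in\rH^1(0,T;\rL^2(\Omega))\cap\rC([0,T];\rV),
\]
and $\nabla^2v$ and $\nabla q$ are square integrable over the fluid region in space-time. It is \emph{steady} if $(v,h)$ does not depend on time. In that case, the ball travels parallel to the walls with constant velocity and spin.

The mean of $U$ over $B_h$ is $U(h)-\eps^2/5$. Therefore the acceleration $\del_tu+((u-\ell^\parallel)\cdot\nabla)u$ equals $\del_tv+\cN_h(v)$, where
\begin{gather*}
 \cN_h(v)=\cL_hv+\tfrac{\eps^2}{5}\del_1v+\cQ_h(v,v),\\
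 \cL_hv=(U-U(h))\del_1v+U'v_3e_1,\qquad \cQ_h(v,w)=\bigl((v-\langle v\rangle^\parallel)\cdot\nabla\bigr)w.
\end{gather*}
The embedding $\rV\hookrightarrow\rL^2\cap\rL^6$ yields, for $v,w,\varphi\in\rV$,
\begin{equation}\label{eq:tri}
 |\langle v\rangle|\le C\eps^{-1/2}\|\nabla v\|,\qquad
 |(\cQ_h(v,w),\varphi)|\le C\eps^{-1/2}\|\nabla v\|\,\|\nabla w\|\,\|\nabla\varphi\|.
\end{equation}
Moreover, $(\cQ_h(v,w),w)=0$.

\begin{lem}\label{lem:mono}
In the above regularity class, and for $v(t)$ compatible with $h(t)$, the system \eqref{eq:FSI} is equivalent to
\begin{equation}\label{eq:mono}
 R(\del_tv+\cN_h(v),\varphi)+(\nabla v,\nabla\varphi)=0\quad\text{for all }\varphi\in\rV_{h},\qquad h'=\langle v_3\rangle.
\end{equation}
\end{lem}

\begin{proof}
Compactly supported fields are dense in $\rV_h$. Indeed, one approximates $\varphi$ in $\rV$ and subtracts a solenoidal, compactly supported extension of the error made in $B_h$. So let $\varphi\in\rV_h$ have compact support.

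The Poiseuille stress is symmetric and divergence free in $\Omega$, so we may replace $\Sigma(u,p)$ by $\Sigma(v,q)$ in \eqref{eq:FSI}. In the ball, the acceleration is $\ell'+\omega'\times\zeta+\omega\times(\omega\times\zeta)$ with $\zeta=x-he_3$, and the last term is orthogonal to rigid fields. Hence Newton's laws say that
\[
 R\int_{B_h}(\del_tv+\cN_h(v))\cdot\varphi\rd x=-\int_{\del B_h}\Sigma(v,q)n\cdot\varphi\rd\Gamma.
\]
We add the fluid equation tested with $\varphi$. The surface integrals cancel, and $2(\D v,\D\varphi)=(\nabla v,\nabla\varphi)$ gives \eqref{eq:mono}. Conversely, test functions supported in $\cF_h$ provide the pressure by de Rham's theorem, and general test functions then give Newton's laws.
\end{proof}

\section{Energy stability and the lift function}\label{sec:lift}

The energy stability threshold $R_E$ of the Poiseuille flow is defined by
\[
 R_E^{-1}=\sup\Bigl\{-\int_\Omega U'y_1y_3\rd x: y\in\rV,\ \|\nabla y\|=1\Bigr\}.
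\]
Poincar\'e's inequality gives $R_E\ge\pi^2/4$. The numerical value, which we do not use, is about $49.6$, see \cite{JC}. By definition,
\begin{equation}\label{eq:coercive}
 \|\nabla y\|^2+R(\cL_hy,y)\ge(1-R/R_E)\|\nabla y\|^2\quad\text{for all }y\in\rV.
\end{equation}

Let $\Phi(x)=\frac1{8\pi}(|x|^{-1}\Id+|x|^{-3}x\otimes x)$ be the Oseen tensor, and put
\[
 M_*=\Phi e_3,\qquad A_*=\tfrac{10\pi}{3}(\del_3\Phi e_1+\del_1\Phi e_3)=-\frac52\,\frac{x_1x_3}{|x|^5}\,x.
\]
We need a solenoidal cut-off. Let $\rho>0$, and let $a$ be a field that is smooth near the sphere $|x|=\rho/2$ and has zero flux through it. We set $\Pi a=a$ for $|x|\le\rho/2$ and $\Pi a=0$ for $|x|\ge\rho$. In the shell between, $\Pi a$ is the solution of the homogeneous Stokes equations with these boundary values. The map $\Pi$ is linear and commutes with orthogonal transformations. The $\rC^1$-norm of $\Pi a$ in the shell is controlled by the $\rC^3$-norm of $a$ on the inner sphere.

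Let $|h|<1$ and $0\le R<R_E$, and choose $\rho<1-|h|$. We consider
\begin{equation}\label{eq:singular}
\begin{aligned}
 -\Delta m_*+\nabla q_1&=e_3\,\delta_{he_3}, & m_*&\in(\Pi M_*)(\cdot-he_3)+\rV,\\
 -\Delta w_R+R\cL_hw_R+\nabla q_2&=\tfrac{10\pi}3U'(h)(e_1\del_3+e_3\del_1)\delta_{he_3},\quad & w_R&\in U'(h)(\Pi A_*)(\cdot-he_3)+\rV.
\end{aligned}
\end{equation}
With $r=|x-he_3|$, the operator $\cL_h$ maps the singular part of $w_R$ to a compactly supported function of size $O(r^{-2})$, which lies in $\rL^{6/5}\hookrightarrow\rV'$. By \eqref{eq:coercive} and the Lax-Milgram lemma, both problems are uniquely solvable, and the solutions do not depend on $\rho$. The \emph{lift function} is
\begin{equation}\label{eq:fR}
 f_R(h)=-\,\mathrm{p.v.}\int_\Omega\cL_hw_R\cdot m_*\rd x.
\end{equation}
The integrand is the sum of an integrable function and a compactly supported function of size $O(r^{-3})$ that is odd about $he_3$. Thus the principal value exists, and it may be computed by removing either the balls $r<s$ or the layers $|z-h|<s$. Reflection in the midplane shows that $f_R$ is odd. The problem for $w_R$ is the outer problem of \cite{SH}.

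\begin{prop}\label{prop:signs}
The lift function has the following properties.
\begin{enumerate}[(a)]
\item The function $f_0$ is differentiable at $0$, and $f_0'(0)>0$.
\item If $R_1<R_E$, then $f_R(h)\to-\frac{55}{144}$ as $h\to1$, uniformly in $R\in[0,R_1]$.
\end{enumerate}
\end{prop}

Since $U'(1)^2=4$, the limit in (b) agrees with the coefficient $55/576$ found formally for a single wall by Cox and Hsu \cite{CH}.

For the proof, let $0\le h<1$ and $k>0$, and let primes denote derivatives in $z$. Let $G(z,h)$ be the Green function of $(\del_z^2-k^2)^2$ on $(-1,1)$ with $G=G'=0$ at $z=\pm1$, and set $S=(\del_h^2+k^2)G$. Their counterparts on $(-\infty,1)$ are $G^+=k^{-3}g^+$ and $S^+=k^{-1}\sigma^+$, where, with $\tau=k(1-z)$ and $b=k(1-h)$,
\begin{equation}\label{eq:half}
\begin{aligned}
 g^+&=\tfrac14(1+|\tau-b|)\mre^{-|\tau-b|}-\tfrac14(1+\tau+b+2\tau b)\mre^{-\tau-b},\\
 \sigma^+&=\tfrac12|\tau-b|\mre^{-|\tau-b|}-\tfrac12(b-\tau+2\tau b)\mre^{-\tau-b}.
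\end{aligned}
\end{equation}
For $k\ge1$, the differences $G-G^+$ and $S-S^+$ solve the homogeneous equation, with boundary data bounded by a polynomial in $k$ times $\mre^{-k}$. The energy estimate for this equation gives
\begin{equation}\label{eq:close}
 |\del_z^i(G-G^+)|+|\del_z^i(S-S^+)|\le C\mre^{-2k/3}\quad\text{for }i=0,1\text{ and }k\ge1.
\end{equation}
It follows that, uniformly in $h\in[0,1)$,
\begin{equation}\label{eq:green}
 (1+k)^3|G|+(1+k)^2|G'|+(1+k)|S|+|S'|\le C\mre^{-k|z-h|/4}.
\end{equation}
This bound also holds for $k\le1$, because the boundary value problem remains uniquely solvable at $k=0$. Finally, for fixed $k$, the functions $G$, $G^+$ and their first derivatives in $z$ tend to zero as $h\to1$, since both kernels are symmetric and of class $\rC^1$.

\begin{lem}\label{lem:fourier}
For $0\le h<1$, we have $f_0(h)=\frac53h\int_0^\infty k^3J(k,h)\rd k$, where
\begin{equation}\label{eq:J}
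\begin{aligned}
 J(k,h)&=\int_{-1}^1\bigl(U'SG'-(U-U(h))(S'G'+k^2SG)\bigr)\rd z\\
 &=\int_{-1}^1G\,\bigl((U-U(h))(S''-k^2S)+2S\bigr)\rd z.
\end{aligned}
\end{equation}
The integral over $k$ depends continuously on $h$.
\end{lem}

\begin{proof}
The two expressions in \eqref{eq:J} agree by integration by parts. Here $S''$ may be understood pointwise, since $U-U(h)$ vanishes at the jump of $S'$.

A solenoidal solution of $-\Delta u+\nabla q=K$ satisfies
\[
 \Delta^2u_3=\del_3(\del_1K_1+\del_2K_2)-(\del_1^2+\del_2^2)K_3,\qquad
 -\Delta(\del_1u_2-\del_2u_1)=\del_1K_2-\del_2K_1.
\]
We apply this to \eqref{eq:singular} with $R=0$ and take the horizontal Fourier transform, with variable $\xi$ and $k=|\xi|$. Note that $u_3$, $\del_3u_3$ and $\del_1u_2-\del_2u_1$ vanish on the walls. With $\gamma=\frac{10\pi}3U'(h)$, we obtain
\begin{equation}\label{eq:FT}
 \widehat m_*=(\mri\xi G',k^2G),\qquad \widehat w_{0,3}=\mri\gamma\xi_1S,\qquad \xi\cdot\widehat w_0^{\parallel}=-\gamma\xi_1S'.
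\end{equation}
Hence $\widehat{\cL_hw_0}\cdot\overline{\widehat m_*}$ equals $\gamma\xi_1^2$ times the first integrand in \eqref{eq:J}. Let $J_s$ be the integral of this integrand over $|z-h|>s$. Plancherel's theorem yields
\[
 -\int_{\Omega\cap\{|z-h|>s\}}\cL_hw_0\cdot m_*\rd x=-\frac{\gamma}{4\pi}\int_0^\infty k^3J_s\rd k=\frac53h\int_0^\infty k^3J_s\rd k.
\]

It remains to show that $|J_s|\le C(1+k)^{-5}$, uniformly in $s$ and locally uniformly in $h$. For $k\le1$, this follows from \eqref{eq:green}. For $k\ge1$, we may replace $G$ and $S$ by the contributions of the first summands in \eqref{eq:half}, at the cost of an exponentially small error. These are even in $z-h$. We insert
\[
 U-U(h)=U'(h)(z-h)-(z-h)^2,\qquad U'=U'(h)-2(z-h).
\]
The terms containing $U'(h)$ are odd in $z-h$, so their integral is exponentially small. The other terms contribute $O(k^{-5})$ by scaling. Dominated convergence completes the proof.
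\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:signs}(a)]
Let $h=0$, so that $G$ and $S$ are even. We abbreviate $s=\sinh k$, $c=\cosh k$, $D=k+sc$ and $\tau=kz$. For $0<z<1$, we have $G=g/(4k^3D)$ and $S=\sigma/(2kD)$, where
\begin{align*}
 g&=D(\tau\cosh\tau-\sinh\tau)+(s^2-k^2)\cosh\tau-s^2\tau\sinh\tau,\\
 \sigma&=D\tau\cosh\tau-k^2\cosh\tau-c^2\tau\sinh\tau.
\end{align*}
Indeed, the even extensions of the terms containing $D$ produce the required singularities at $z=0$. The other terms are even solutions of the homogeneous equation, and both functions have a double zero at $\tau=k$. The second formula in \eqref{eq:J} becomes
\[
 J(k,0)=\frac1{2k^5D^2}\int_0^kg\psi\rd\tau,
\]
where
\[
 \psi=\sigma-\tfrac12\tau^2(\del_\tau^2\sigma-\sigma)=(c^2\tau^2+D\tau-k^2)\cosh\tau-(D\tau^2+c^2\tau)\sinh\tau.
\]
With $d=\cosh2k$ and $E=D^2+s^2c^2$, we find $2g\psi=P_0+P_1\cosh2\tau+P_2\sinh2\tau$ for
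\begin{align*}
 P_0&=D\tau^3-k^2c^2\tau^2-D(1+2k^2)\tau-k^2(s^2-k^2),\\
 P_1&=Dd\,\tau^3+(2E-k^2c^2)\tau^2+D(d-2k^2)\tau-k^2(s^2-k^2),\\
 P_2&=-E\tau^3-D(2d-k^2)\tau^2-(E-k^2d)\tau+Dk^2.
\end{align*}
Integrating, and using $d^2=1+4s^2c^2$, we get
\begin{align*}
 \int_0^kP_0\rd\tau&=\tfrac1{12}k^5-sc\bigl(\tfrac34k^4+\tfrac12k^2\bigr)-d\bigl(\tfrac16k^5+\tfrac12k^3\bigr),\\
 \int_0^k(P_1\cosh2\tau+P_2\sinh2\tau)\rd\tau&=sc\bigl(k^4+\tfrac34k^2-\tfrac98\bigr)-\tfrac34k^3d-k^3-\tfrac98k+D\bigl(\tfrac98d-\tfrac54k^2\bigr).
\end{align*}
In terms of $\nu=2k$, this means that $\int_0^kg\psi\rd\tau=\Lambda(\nu)/768$, where
\[
 \Lambda(\nu)=216(\cosh\nu-1)(\nu+\sinh\nu)+(3\nu^4-48\nu^2)\sinh\nu-(60\nu^3+2\nu^5)\cosh\nu+\nu^5-108\nu^3.
\]
Since $f_0$ is odd, Lemma~\ref{lem:fourier} gives
\begin{equation}\label{eq:slope}
 f_0'(0)=\frac5{576}\int_0^\infty\frac{\Lambda(\nu)}{\nu^2(\nu+\sinh\nu)^2}\rd\nu.
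\end{equation}

The integrand changes sign, so we estimate its negative and positive parts. Write $\Lambda=\sum\lambda_j\nu^j/j!$, where $j$ is odd. Then $\lambda_1=\lambda_3=\lambda_5=0$. With $(j)_i=j(j-1)\cdots(j-i+1)$, we have
\[
 \lambda_j=108\cdot2^j+216(j-1)+3(j)_4-\bigl(48(j)_2+60(j)_3+2(j)_5\bigr)\quad\text{for }j\ge7.
\]
Thus $\lambda_7=-2016$ and $\lambda_9=2160$. For $j=11$, the bracket equals $175560<108\cdot2^{11}$. When $j\ge11$ increases by $2$, the bracket grows at most by the factor $\frac{13\cdot12}{8\cdot7}<4$. Hence $\lambda_j>0$ for all odd $j\ge9$, and $\Lambda(\nu)\ge-\frac25\nu^7$. The negative part of the integrand in \eqref{eq:slope} therefore has integral at most
\[
 \frac25\int_0^\infty\frac{\nu^5}{\sinh^2\nu}\rd\nu=3\sum_{j\ge1}j^{-5}<4.
\]
For $\nu\ge12$, we have $3\nu^4\ge48\nu^2$ and $\nu^5\ge108\nu^3$, as well as
\[
 60\nu^3+2\nu^5\le\tfrac52\nu^5\le10\sinh\nu,\qquad \cosh\nu\le\nu+\sinh\nu\le2(\cosh\nu-1).
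\]
Consequently, $\Lambda(\nu)\ge98(\nu+\sinh\nu)^2$ there, and the integral over $(12,\infty)$ is at least $98/12>8$. This proves $f_0'(0)>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:signs}(b)]
We first treat $R=0$. Let $J^+$ be defined as in \eqref{eq:J}, with $G^+$, $S^+$ and integration over $(-\infty,1)$. By \eqref{eq:half}--\eqref{eq:green}, the function $J$ is bounded, and $|J-J^+|\le C\mre^{-k/8}$ for $k\ge1$. For fixed $k$, both $J$ and $J^+$ tend to zero as $h\to1$. Therefore
\[
 \int_0^\infty k^3J\rd k-\int_1^\infty k^3J^+\rd k\to0\quad\text{as }h\to1.
\]
In the variables of \eqref{eq:half}, we have $U-U(h)=2h(\tau-b)/k-(\tau-b)^2/k^2$. Hence
\[
 J^+=2hk^{-4}j_1(b)+k^{-5}j_2(b),
\]
where $j_2$ is bounded, $j_2(b)\to0$ as $b\to0$, and
\[
 j_1(b)=\int_0^\infty(\tau-b)\,g^+\,\bigl(-\mre^{-|\tau-b|}+(2b-1)\mre^{-\tau-b}\bigr)\rd\tau.
\]
Multiplying out gives four elementary integrals, and we obtain
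\begin{align*}
 4\mre^{2b}j_1(b)&=-\tfrac12(1+b)^2+(2b-1)\bigl(\tfrac12-\tfrac12b^2-\tfrac13b^3\bigr)\\
 &\quad+\bigl(\tfrac12(1+b)^2-\tfrac12b^2-\tfrac23b^3-\tfrac13b^4\bigr)-(2b-1)\bigl(\tfrac12-b^2\bigr)
 =-b^2+\tfrac23b^3-b^4.
\end{align*}
Thus $\int_0^\infty j_1(b)b^{-1}\rd b=-\frac{11}{96}$. The contribution of $j_2$ vanishes in the limit by dominated convergence. We conclude that $f_0(h)\to-\frac53\cdot2\cdot\frac{11}{96}=-\frac{55}{144}$.

Now let $R\le R_1$. The difference $w_R-w_0$ belongs to $\rV$, and \eqref{eq:coercive} gives $\|\nabla(w_R-w_0)\|\le C\|\cL_hw_0\|_{\rV'}$. Hence
\[
 |f_R(h)-f_0(h)|\le C\|\cL_hw_0\|_{\rV'}\,\|m_*\|.
\]
By \eqref{eq:green}, \eqref{eq:FT} and dominated convergence, $\|m_*\|\to0$ as $h\to1$.

It remains to bound the first factor. The Fourier transform of the vertical vorticity of $w_0$ is $\mri\gamma\xi_2\del_hG_D$, where $G_D$ is the Dirichlet Green function of $k^2-\del_z^2$. Its explicit form gives $|\del_hG_D|\le\mre^{-k|z-h|}$. Together with \eqref{eq:green} and \eqref{eq:FT}, this shows that $|\widehat w_0|\le C\mre^{-k|z-h|/4}$. Thus $|\widehat{\cL_hw_0}|\le C\mre^{-k|z-h|/8}$, and
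\[
 \|\cL_hw_0\|_{\rV'}^2\le C\int_{\R^2}\int_{-1}^1(1+k)^{-2}\mre^{-k|z-h|/4}\rd z\rd\xi\le C\int_0^\infty k(1+k)^{-3}\rd k
\]
is bounded uniformly in $h$.
\end{proof}

\section{Main results}\label{sec:main}

The first main result provides global solutions, justifies the migration law and describes the long-time behavior. In both theorems, we write $I=[-1+\delta,1-\delta]$.

\begin{thm}\label{thm:law}
Let $0<R_1<R_E$, and let $\delta>0$ be sufficiently small in terms of $R_1$. Then there are $\eps_0,c_0,c,C>0$ such that the following holds for all $R\in(0,R_1]$ and $\eps\in(0,\eps_0]$.
\begin{enumerate}[(a)]
\item There are an odd, real analytic function $f_{R,\eps}$ on $I$ and a continuous family $(v_h)_{h\in I}$ in $\rV$ such that $v_h$ is compatible with $h$, $\|\nabla v_h\|\le C\eps^{3/2}$ and
\[
 \lim_{\eps\to0}\ \sup_{0<R\le R_1}\|f_{R,\eps}-f_R\|_{\rC^1(I)}=0.
\]
The function $f_{R,\eps}$ has finitely many zeros, and $(v_h,h)$ is a steady solution for each zero $h$.
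\item Let $|h_0|\le1-2\delta$, and let $\vin\in\rV$ be compatible with $h_0$ and satisfy $\|\nabla\vin\|\le c_0\eps^{1/2}$. Then \eqref{eq:FSI} has a unique global strong solution, and $h(t)\in I$ for all $t\ge0$. With $d_0=\eps^{-1/2}\|\nabla(\vin-v_{h_0})\|$, we have
\begin{equation}\label{eq:law}
 \bigl|h'(t)-R\eps^3f_{R,\eps}(h(t))\bigr|\le CR^2\eps^4\,|f_{R,\eps}(h(t))|+Cd_0\,\mre^{-ct/R}\quad\text{for all }t\ge0.
\end{equation}
\item For each such solution, there is a zero $h_\infty$ of $f_{R,\eps}$ such that $h(t)\to h_\infty$ and $v(t)\to v_{h_\infty}$ in $\rH^1(\Omega)$ as $t\to\infty$.
\end{enumerate}
\end{thm}

In particular, let $R$ and $h_0$ be fixed, and let $\eps\to0$ and $d_0\to0$. Then \eqref{eq:law} and Gronwall's inequality show that $s\mapsto h(s/(R\eps^3))$ converges locally uniformly to the solution of $H'=f_R(H)$ with $H(0)=h_0$.

The second main result is the Segr\'e-Silberberg effect.

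\begin{thm}\label{thm:SS}
There are absolute constants $R_0\in(0,R_E)$ and $\alpha\in(0,\frac12)$ with the following property. Consider Theorem~\ref{thm:law} with $R_1=R_0$ and $\delta\le\alpha/2$. After decreasing $\eps_0$, $c_0$ and increasing $C$, the following holds for all $R\in(0,R_0]$ and $\eps\in(0,\eps_0]$.
\begin{enumerate}[(a)]
\item If the data in Theorem~\ref{thm:law}(b) satisfy $|h_0|>CRd_0$, then $h_\infty$ has the sign of $h_0$, and
\[
 \alpha<|h_\infty|<1-\alpha.
\]
\item The steady motion along the midplane is unstable. There is $h_*\in(\alpha,1-\alpha)$ such that $\pm h_*$ are heights of asymptotically stable steady motions.
\end{enumerate}
\end{thm}

Stability refers to compatible perturbations of $(v,h)$ in $\rV\times\R$. The condition in (a) holds for every $h_0\ne0$ if $\vin=v_{h_0}$. If the ball is inserted into the undisturbed flow at the local fluid velocity, one can take $\vin$ supported in $B(h_0e_3,2\eps)$ with $\|\nabla\vin\|\le C\eps^{3/2}$. Then (a) applies to all admissible $h_0$ outside a layer of width $O(R\eps)$ around the midplane.

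\begin{rem}\label{rem:limits}
The computations in \cite{HL,VC,SH} indicate that $f_0$ has exactly one zero in $(0,1)$, close to $0.6$. We neither prove nor use this. The constant $R_0$ is not made explicit, and the circular pipe is not treated here.
\end{rem}

\section{Transformation to a fixed domain and the fluid-structure operator}\label{sec:trafo}

From now on, $R_1$ and $\delta$ are fixed, $R\le R_1$, $h\in I$, $\rho=\delta/4$ and $\eps\le\rho/4$. Unless stated otherwise, constants depend only on $R_1$ and $\delta$, and $\eps$ is small in terms of these.

We use a transformation of the type in \cite{IW,BHR}. Since only the height varies, it can be chosen affine in $h$. Take $\theta\in\rC^\infty([-1,1])$ with $\theta=1$ on $[-\rho,\rho]$, $\theta(\pm1)=0$ and $|\theta'|\le(1-2\rho)^{-1}$. Then $z\mapsto z+h\theta(z)$ is a diffeomorphism of $[-1,1]$. We define
\[
 (T_h\eta)(x_1,x_2,z+h\theta(z))=\frac{\eta^\parallel(x)}{1+h\theta'(z)}+\eta_3(x)e_3.
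\]
This map preserves solenoidality, and on the layer $|z|\le\rho$ it acts as the translation by $he_3$. It is an isomorphism of $\rL^2$ and of $\rV$, uniformly in $h$, and it maps $\rV_0$ onto $\rV_h$. For $\eta\in\rV$, the map $h\mapsto T_h\eta$ is continuous into $\rV$ and continuously differentiable into $\rL^2$, with
\begin{equation}\label{eq:dT}
 \|(\del_hT_h)\eta\|\le C\|\nabla\eta\|.
\end{equation}
Consider the forms
\begin{equation}\label{eq:forms}
\begin{gathered}
 \mathfrak a_h(\eta,\phi)=(\nabla T_h\eta,\nabla T_h\phi),\qquad (T_h\eta,T_h\phi),\qquad ((\del_hT_h)\eta,T_h\phi),\\
 (\cL_hT_h\eta,T_h\phi),\qquad (\cQ_h(T_h\eta,T_h\tilde\eta),T_h\phi).
\end{gathered}
\end{equation}
After the change of variables, their coefficients are polynomials in $h$, $(1+h\theta')^{-1}$ and fixed smooth functions of $z$. Thus they extend holomorphically to a complex neighborhood of $I$ that does not depend on $\eps$.

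The next lemma records how the elliptic estimates depend on the radius.

\begin{lem}\label{lem:ell}
Let $g\in\rL^2(\Omega)^3$, and let $y\in\rV_h$ satisfy $(\nabla y,\nabla\varphi)=(g,\varphi)$ for all $\varphi\in\rV_h$. Then $y\in\rH^2(\cF_h)$, and
\[
 \eps^{1/2}\|\nabla^2y\|_{\rL^2(\cF_h)}+\|y\|_{\rL^\infty(\Omega)}+\|\nabla y\|_{\rL^3(\Omega)}\le C\bigl(\eps^{1/2}\|g\|+\eps^{-1/2}\|\nabla y\|\bigr).
\]
\end{lem}

\begin{proof}
The estimate is scale invariant, so we dilate the ball to radius $1$. The field $y$ solves the Stokes equations in the fluid domain. We cover this domain by sets $O$ of unit size, with enlargements $O'$ of bounded overlap, and we let $O'$ contain the ball whenever it meets it. The local $\rH^2$-estimates for the Stokes system in the interior and at a smooth no-slip boundary \cite[Sections~IV.4 and~IV.5]{Ga11} give
\[
 \|\nabla^2y\|_{\rL^2(O)}\le C\bigl(\|g\|_{\rL^2(O')}+\|\nabla y\|_{\rL^2(O')}\bigr).
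\]
Here the pressure is controlled modulo constants by the right-hand side. The zero order term is removed by Poincar\'e's inequality, after subtracting the mean of $y$ in the interior case and its rigid motion near the ball. The gradient of this rigid motion is controlled by $\|\nabla y\|_{\rL^2(O')}$. Summing the squares proves the estimate for $\nabla^2y$. The other two follow from Sobolev embeddings on the sets $O$, the bound $\|y\|_{\rL^6}\le C\|\nabla y\|$, and the rigidity of $y$ in the ball.
\end{proof}

Let $\rX_0$ be the closure of $\rV_0$ in $\rL^2(\Omega)^3$, and let $\rX_1=\{\eta\in\rV_0:\eta|_{\cF_0}\in\rH^2(\cF_0)\}$. We denote by $\cA(h)$ the self-adjoint operator on $\rX_0$ associated with the form $\mathfrak a_h$ on $\rV_0$. The bounded, positive definite mass operator $\cM(h)$ on $\rX_0$ is given by $(\cM(h)\eta,\phi)=(T_h\eta,T_h\phi)$. The \emph{fluid-structure operator} is $\cM(h)^{-1}\cA(h)$. As in \cite{TT}, the added mass is contained in the orthogonal projection onto $\rX_0$, so it need not be computed.

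\begin{prop}\label{prop:MR}
The operator $\cM(h)^{-1}\cA(h)$ has domain $\rX_1$ and depends smoothly on $h$ as a bounded operator from $\rX_1$ to $\rX_0$. It has maximal $\rL^2$-regularity on bounded intervals, with trace space $\rV_0$. The same is true after adding a perturbation of relative bound zero.
\end{prop}

\begin{proof}
The domain is contained in $\rX_1$ by Lemma~\ref{lem:ell}. Conversely, let $\eta\in\rX_1$, and integrate by parts in $\mathfrak a_h(\eta,\phi)=2\int_{\cF_h}\D T_h\eta:\D T_h\phi\rd x$. Since $\phi$ is rigid in the ball, the surface integral is bounded by an $\eps$-dependent multiple of $\|\eta\|_{\rX_1}\|\phi\|$. This gives the other inclusion, and the smooth dependence follows from the form of the coefficients.

The operator is self-adjoint and positive for the scalar product $(\cM(h)\cdot,\cdot)$, with form domain $\rV_0$. Its negative thus generates an analytic semigroup, and this property is stable under perturbations of relative bound zero. On Hilbert spaces, it implies maximal $\rL^2$-regularity, see \cite[Chapter~3]{PS}.
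\end{proof}

\section{Lifting operators and quasi-steady states}\label{sec:steady}

\subsection{Lifting operators}

For $j=1,2$, let $A_j$ minimize the Dirichlet integral among the solenoidal fields $A\in\dot\rH^1(\R^3)^3$ for which $A+x_3^je_1$ is rigid in the unit ball. Then $\nabla A_j$ is orthogonal to the gradients of all solenoidal fields in $\dot\rH^1(\R^3)^3$ that are rigid in the unit ball. In other words, $A_j$ is the exterior Stokes flow around a force-free and torque-free ball. It is Lipschitz continuous. It is also the convolution of $\Phi$ with a compactly supported distribution of mean zero, so $|\nabla^iA_j(x)|\le C_i|x|^{-2-i}$ for $|x|\ge2$.

With $E_0=\frac12(e_1\otimes e_3+e_3\otimes e_1)$, the classical formula for a ball in a shear flow reads
\[
 A_1=-E_0x\quad\text{for }|x|\le1,\qquad A_1=(1-|x|^{-2})A_*-|x|^{-5}E_0x\quad\text{for }|x|>1.
\]
In particular, $A_1$ is odd. We also use Stokes' solution $M$, which equals $e_3/(6\pi)$ in the unit ball and $(1+\frac16\Delta)M_*$ outside. It is even, and it is the Stokes flow generated by the force $e_3$ distributed uniformly over the unit sphere.

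We rescale by setting $A_j^\eps=\eps^jA_j(\cdot/\eps)$ and $M^\eps=\eps^{-1}M(\cdot/\eps)$. Then
\begin{equation}\label{eq:pointwise}
 |\Pi A_j^\eps|+(|x|+\eps)|\nabla\Pi A_j^\eps|\le\frac{C\eps^{j+2}}{(|x|+\eps)^2},\qquad
 |\Pi M^\eps|+(|x|+\eps)|\nabla\Pi M^\eps|\le\frac{C}{|x|+\eps}.
\end{equation}
As $\eps\to0$, we have
\begin{equation}\label{eq:limits}
 \eps^{-3}A_1^\eps\to A_*,\qquad \eps^{-3}A_2^\eps\to0,\qquad M^\eps\to M_*,
\end{equation}
smoothly away from the origin. After applying $\Pi-\Id$, these limits hold in $\dot\rH^1(\R^3)$.

The liftings of the Poiseuille profile and of a unit vertical force are
\[
 a_h=\bigl(U'(h)\Pi A_1^\eps-\Pi A_2^\eps\bigr)(\cdot-he_3),\qquad n_h=(\Pi M^\eps)(\cdot-he_3).
\]
The field $a_h$ is compatible with $h$, and $n_h\in\rV_h$. By \eqref{eq:pointwise},
\begin{equation}\label{eq:norms}
 \|\nabla a_h\|\le C\eps^{3/2},\qquad \|n_h\|\le C,\qquad \|\nabla n_h\|\le C\eps^{-1/2}.
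\end{equation}
For $\varphi\in\rV_h$, extended by zero, the equations for $A_j$ and $M$ imply
\begin{equation}\label{eq:residual}
\begin{aligned}
 (\nabla a_h,\nabla\varphi)&=\bigl(\nabla[(\Pi-\Id)(U'(h)A_1^\eps-A_2^\eps)](\cdot-he_3),\nabla\varphi\bigr)=O(\eps^3)\|\nabla\varphi\|,\\
 (\nabla n_h,\nabla\varphi)-\langle\varphi_3\rangle&=\bigl(\nabla[(\Pi-\Id)M^\eps](\cdot-he_3),\nabla\varphi\bigr)=O(1)\|\nabla\varphi\|.
\end{aligned}
\end{equation}
Let $m_h=n_h+\mu_h\in\rV_h$ be defined by
\begin{equation}\label{eq:mh}
 (\nabla m_h,\nabla\varphi)=\langle\varphi_3\rangle\quad\text{for all }\varphi\in\rV_h.
\end{equation}
By \eqref{eq:residual}, we have $\|\nabla\mu_h\|\le C$. The reflection of vector fields in the plane $x_1=0$ fixes $m_h$ and maps $a_h$ to $-a_h$. Hence
\begin{equation}\label{eq:reversible}
 (\nabla a_h,\nabla m_h)=0,\qquad \langle(a_h)_3\rangle=0.
\end{equation}
This expresses the absence of migration in Stokes flow.

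The following cancellation removes a logarithmic divergence from the lift.

\begin{lem}\label{lem:parity}
Let $r=|x-he_3|$. The function $\cN_h(a_h)$ is supported in $r\le\rho$ and bounded by $C\eps^3r^{-2}$. Its even part with respect to the point $he_3$ is bounded by $C\eps^3r^{-1}$.
\end{lem}

\begin{proof}
We center the coordinates at $he_3$ and write $\beta=U'(h)$ and $a=\Pi A_1^\eps$. Since $a$ is odd, its mean over the ball vanishes. Thus
\[
 \cN_h(a_h)=\beta^2\bigl(z\del_1a+a_3e_1+(a\cdot\nabla)a\bigr)-\beta\bigl(z^2\del_1a+2za_3e_1\bigr)+\mathcal R,
\]
where every term of $\mathcal R$ contains $\Pi A_2^\eps$ or the factor $\eps^2/5$. The first bracket is odd. By \eqref{eq:pointwise}, it is bounded by $C\eps^3(r+\eps)^{-2}$, the second bracket is bounded by $C\eps^3(r+\eps)^{-1}$, and $|\mathcal R|\le C\eps^4(r+\eps)^{-2}\le C\eps^3r^{-1}$.
\end{proof}

\subsection{Quasi-steady states}

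We now look for $v_h=a_h+y_h$, with $y_h\in\rV_h$, such that
\begin{equation}\label{eq:qs}
 (\nabla v_h,\nabla\varphi)+R(\cN_h(v_h),\varphi)=0\quad\text{for all }\varphi\in\rV_h.
\end{equation}
In this subsection, the value $R=0$ is allowed.

\begin{prop}\label{prop:qs}
Problem \eqref{eq:qs} has exactly one solution with $\|\nabla y_h\|\le\eps^{3/2}$. It has the following properties.
\begin{enumerate}[(a)]
\item The map $h\mapsto T_h^{-1}v_h\in\rV$ is real analytic, and $\|\nabla v_h\|+\|\del_hv_h\|\le C\eps^{3/2}$. For fixed $\eps$, the norms $\|v_h\|_{\rH^2(\cF_h)}$ are bounded.
\item The function $f_{R,\eps}(h)=-\eps^{-3}(\cN_h(v_h),m_h)$ is odd, and
\begin{equation}\label{eq:F}
 F(h):=\langle(v_h)_3\rangle=R\eps^3f_{R,\eps}(h).
\end{equation}
Moreover, $f_{R,\eps}$ extends holomorphically to a complex neighborhood of $I$ independent of $R$ and $\eps$, and $|f_{R,\eps}|\le C$ there.
\item We have $f_{R,\eps}\to f_R$ in $\rC^1(I)$ as $\eps\to0$, uniformly in $R\in[0,R_1]$. The map $R\mapsto f_R\in\rC^1(I)$ is continuous.
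\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: existence.} We write $\cN_h(a_h+y)=\cN_h(a_h)+\cL_hy+\cK(y)$, where
\[
 \cK(y)=\tfrac{\eps^2}5\del_1y+\cQ_h(a_h,y)+\cQ_h(y,a_h)+\cQ_h(y,y).
\]
Then \eqref{eq:qs} becomes
\begin{equation}\label{eq:fixed}
 (\nabla y,\nabla\varphi)+R(\cL_hy,\varphi)=-(\nabla a_h,\nabla\varphi)-R(\cN_h(a_h),\varphi)-R(\cK(y),\varphi).
\end{equation}
The left-hand side is coercive by \eqref{eq:coercive}. The first two terms on the right are bounded by $C\eps^3\|\nabla\varphi\|$, because of \eqref{eq:residual}, Lemma~\ref{lem:parity} and $r^{-2}\in\rL^{6/5}_{\mathrm{loc}}$. By \eqref{eq:tri} and \eqref{eq:norms}, the map $\cK\colon\rV\to\rV'$ has Lipschitz constant $C\eps$ on the ball of radius $\eps^{3/2}$, and $\cK(0)=0$. The contraction principle gives a unique solution in this ball, with
\begin{equation}\label{eq:yh}
 \|\nabla y_h\|\le C\eps^3,\qquad \|\cK(y_h)\|_{\rV'}\le C\eps^4.
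\end{equation}
By uniqueness, $v_{-h}$ is the reflection of $v_h$ in the midplane, so $f_{R,\eps}$ is odd. In $\cF_h$, the field $v_h$ solves a stationary Navier-Stokes system with smooth boundary values. The local Stokes estimates, applied first in $\rL^{3/2}$ and then in $\rL^2$, give $\nabla v_h\in\rL^3$ and then the $\rH^2$-bound.

\emph{Step 2: the vertical velocity.} From \eqref{eq:mh}, \eqref{eq:reversible} and \eqref{eq:qs}, we obtain
\[
 \langle(v_h)_3\rangle=\langle(y_h)_3\rangle=(\nabla y_h,\nabla m_h)=(\nabla v_h,\nabla m_h)=-R(\cN_h(v_h),m_h),
\]
which is \eqref{eq:F}. Next, we decompose
\begin{equation}\label{eq:four}
 -\eps^3f_{R,\eps}(h)=(\cN_h(a_h),n_h)+(\cN_h(a_h),\mu_h)+(\cL_hy_h,m_h)+(\cK(y_h),m_h).
\end{equation}
Since $n_h$ is even about $he_3$, only the even part of $\cN_h(a_h)$ enters the first term. By Lemma~\ref{lem:parity}, the resulting integrand is bounded by $C\eps^3r^{-2}$. The second term is $O(\eps^3)$ by the duality of $\rL^{6/5}$ and $\rL^6$, and the third is $O(\eps^3)$ because $\|m_h\|\le C$. The last term is $O(\eps^{7/2})$ by \eqref{eq:norms} and \eqref{eq:yh}. Hence $|f_{R,\eps}|\le C$ on $I$.

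\emph{Step 3: holomorphic extension.} We pull back \eqref{eq:mh}, \eqref{eq:fixed} and \eqref{eq:four} by $T_h$ and extend all forms multilinearly to complex fields. The forms \eqref{eq:forms} are holomorphic in $h$. The two coercive bilinear forms used above are defined on $\rV$ independently of $\eps$. They therefore remain uniformly coercive on a connected complex neighborhood $\mathcal U$ of $I$ that is independent of $R$ and $\eps$.

The liftings are supported where $T_h$ is a translation, so
\[
 T_h^{-1}a_h=-2h\,\Pi A_1^\eps-\Pi A_2^\eps,\qquad T_h^{-1}n_h=\Pi M^\eps.
\]
Consequently, the functionals in \eqref{eq:residual} and the function in Lemma~\ref{lem:parity} become polynomials in $h$, and their bounds hold on $\mathcal U$. The estimates in Steps~1 and~2 are thus valid for $h\in\mathcal U$. The fields $T_h^{-1}\mu_h$ and $T_h^{-1}y_h$ are holomorphic, the latter as a uniform limit of holomorphic iterates. Now \eqref{eq:four} proves (b), and Cauchy's estimate together with \eqref{eq:dT} proves (a).

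\emph{Step 4: the limit.} Fix $h\in I$, and consider sequences $\eps\to0$ and $R\to\overline R$. Let $a_*$ and $n_*$ be the singular parts of $w_{\overline R}$ and $m_*$ in \eqref{eq:singular}. By \eqref{eq:limits}, we have $\eps^{-3}\cN_h(a_h)\to\cL_ha_*$ and $n_h\to n_*$ almost everywhere. By dominated convergence, these limits also hold in $\rL^{6/5}$ and $\rL^2$, respectively. Along a subsequence, $\eps^{-3}y_h\rightharpoonup y_*$ and $\mu_h\rightharpoonup\mu_*$ in $\rV$.

Smooth solenoidal fields with compact support in $\Omega\setminus\{he_3\}$ are dense in $\rV$. Indeed, a smooth solenoidal field has a local vector potential vanishing at $he_3$, and cutting off this potential at scale $s$ changes the field by $O(s^{1/2})$ in $\rV$. Each of these fields belongs to $\rV_h$ for small $\eps$. Using \eqref{eq:residual} and \eqref{eq:yh}, we may therefore pass to the limit in \eqref{eq:mh} and \eqref{eq:fixed}. We find that
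\[
 n_*+\mu_*=m_*,\qquad a_*+y_*=w_{\overline R}.
\]
Testing \eqref{eq:mh} with $\mu_h$ and using \eqref{eq:residual} shows that $\|\nabla\mu_h\|\to\|\nabla\mu_*\|$. Thus $\mu_h$ converges strongly in $\rV$, and $m_h\to m_*$ in $\rL^2$.

We divide \eqref{eq:four} by $\eps^3$. By dominated convergence for the even part, the first term tends to $\mathrm{p.v.}\int\cL_ha_*\cdot n_*\rd x$. The other terms tend to $(\cL_ha_*,\mu_*)$, $(\cL_hy_*,m_*)$ and $0$. Hence $f_{R,\eps}(h)\to f_{\overline R}(h)$, and the limit does not depend on the subsequence. By (b) and Vitali's theorem, the convergence holds in $\rC^1(I)$. Since the sequences were arbitrary and $[0,R_1]$ is compact, both assertions in (c) follow.
\end{proof}

\section{Global strong well-posedness and the migration law}\label{sec:global}

We subtract the quasi-steady state at the current height and put $y=v-v_{h(t)}\in\rV_{h(t)}$. By \eqref{eq:qs}, problem \eqref{eq:mono} is equivalent to
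\begin{equation}\label{eq:y}
 R(\del_ty+g_0,\varphi)+(\nabla y,\nabla\varphi)=0\quad\text{for all }\varphi\in\rV_h,\qquad h'=F(h)+\langle y_3\rangle,
\end{equation}
where
\[
 g_0=\cL_hy+\tfrac{\eps^2}5\del_1y+\cQ_h(v_h+y,y)+\cQ_h(y,v_h)+h'\del_hv_h.
\]
We also write $y=T_h\eta$, $\dot y=T_h\eta'$ and $g=g_0+h'(\del_hT_h)\eta$, so that $\del_ty+g_0=\dot y+g$. By Proposition~\ref{prop:qs}(b),
\begin{equation}\label{eq:Fbound}
 |F|+|F'|\le CR\eps^3\quad\text{on }I.
\end{equation}

\begin{lem}\label{lem:local}
Let $|h_0|<1-\delta$, and let $\vin$ be compatible with $h_0$. Then there is a unique strong solution with $|h|<1-\delta$ on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $\sup|h|=1-\delta$ or $\eta\notin\rH^1(0,T_*;\rX_0)\cap\rL^2(0,T_*;\rX_1)$.
\end{lem}

\begin{proof}
We use the following result, see \cite[Theorem~5.1.1]{PS}. Suppose that $A$ and $N$ are locally Lipschitz maps from an open subset of the trace space into the bounded operators from the domain to the ground space, and into the ground space, respectively. If $A(\zeta_0)$ has maximal $\rL^2$-regularity, then $\zeta'+A(\zeta)\zeta=N(\zeta)$, $\zeta(0)=\zeta_0$, has a unique local solution in the maximal regularity class.

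Let $\mathbb P$ be the orthogonal projection onto $\rX_0$. Then \eqref{eq:y} reads
\[
 \eta'+R^{-1}\cM(h)^{-1}\cA(h)\eta=-\cM(h)^{-1}\mathbb PT_h^*g,\qquad h'=F(h)+\langle(T_h\eta)_3\rangle,
\]
where $h'$ in $g$ is replaced by means of the second equation. We include the map
\[
 \tilde y\mapsto\cQ_h(v_h+y,\tilde y)+\cQ_h(\tilde y,v_h)
\]
in the quasilinear part. After pulling back, it is bounded from $\rX_1$ to $\rL^2$ and locally Lipschitz in $(\eta,h)\in\rV_0\times I$. Its relative bound is zero, since for fixed $\eps$ the norms $\|\tilde\eta\|_{\rL^\infty}$ and $\|\nabla\tilde\eta\|_{\rL^3}$ are bounded by a multiple of $\|\tilde\eta\|_{\rV}^{1/2}\|\tilde\eta\|_{\rX_1}^{1/2}$. By \eqref{eq:forms} and Proposition~\ref{prop:qs}(a), the remaining terms are locally Lipschitz from $\rV_0\times I$ into $\rX_0\times\R$.

Proposition~\ref{prop:MR} and Lemma~\ref{lem:mono} now give existence and uniqueness. If $T_*<\infty$ and neither alternative holds, then $(\eta,h)$ has a limit at $T_*$ in $\rV_0\times(-1+\delta,1-\delta)$. The solution can then be continued, which contradicts maximality.
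\end{proof}

The next estimate is the core of the dynamical argument.

\begin{prop}\label{prop:slaving}
Suppose that $\|\nabla y\|\le\eps^{1/2}$ on $[0,T)$, where $T\le T_*$ is finite. Then
\begin{equation}\label{eq:slaving}
 \|\nabla y(t)\|\le C\mre^{-ct/R}\|\nabla y(0)\|+CR\eps^{3/2}|F(h(t))|\quad\text{for }0\le t<T.
\end{equation}
Moreover, $\eta\in\rH^1(0,T;\rX_0)\cap\rL^2(0,T;\rX_1)$.
\end{prop}

\begin{proof}
We first test \eqref{eq:y} with $y$. The terms $\del_1y$ and $\cQ_h(v_h+y,y)$ drop out. By \eqref{eq:tri} and Proposition~\ref{prop:qs}(a),
\[
 |(\cQ_h(y,v_h),y)|+|h'(\del_hv_h,y)|\le C\eps\|\nabla y\|^2+C\eps^{3/2}|F(h)|\,\|\nabla y\|.
\]
Thus \eqref{eq:coercive} and Young's inequality give, for small $\eps$,
\begin{equation}\label{eq:E0}
 R\ddt\|y\|^2+c\|\nabla y\|^2\le CR^2\eps^3F(h)^2.
\end{equation}

Next, we multiply the operator equation by $R^2\cM(h)\eta'$ and use
\[
 \ddt\mathfrak a_h(\eta,\eta)=2(\cA(h)\eta,\eta')+h'(\del_h\mathfrak a_h)(\eta,\eta).
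\]
The assumption and \eqref{eq:tri} imply $|h'|\le C$. We obtain
\begin{equation}\label{eq:E1}
 R^2\|\dot y\|^2+R\ddt\|\nabla y\|^2\le R^2\|g\|^2+C\|\nabla y\|^2.
\end{equation}
By H\"older's inequality, the $\rL^2$-norm of the two $\cQ_h$-terms in $g$ is at most
\[
 C(\|\nabla v_h\|+\|\nabla y\|)\bigl(\|y\|_{\rL^\infty}+\|\nabla y\|_{\rL^3}+\eps^{-1/2}\|\nabla y\|\bigr).
\]
The first factor is $O(\eps^{1/2})$. For the second, we apply Lemma~\ref{lem:ell} with right-hand side $-R(\dot y+g)$. Estimating the other terms of $g$ by \eqref{eq:dT} and Proposition~\ref{prop:qs}(a), we find
\begin{equation}\label{eq:g}
 \|g\|\le C\|\nabla y\|+C\eps^{3/2}|F(h)|+C\eps(\|\dot y\|+\|g\|).
\end{equation}
For small $\eps$, the last terms can be absorbed in \eqref{eq:g} and \eqref{eq:E1}. We add a large multiple $K$ of \eqref{eq:E0} and set $\cH=\|\nabla y\|^2+K\|y\|^2$, which is equivalent to $\|\nabla y\|^2$. This gives constants $c_1,C_1>0$ with
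\begin{equation}\label{eq:H}
 R\cH'+2c_1\cH+\tfrac12R^2\|\dot y\|^2\le C_1R^2\eps^3F(h)^2.
\end{equation}
The last assertion follows from \eqref{eq:H}, \eqref{eq:g} and Lemma~\ref{lem:ell}.

Finally, $F(h(t))$ varies slowly. By \eqref{eq:y} and \eqref{eq:Fbound},
\[
 \Bigl|\ddt F(h)^2\Bigr|\le CR\eps^3\bigl(F(h)^2+\eps^{-1}\cH\bigr).
\]
For $Z=\cH-2c_1^{-1}C_1R^2\eps^3F(h)^2$ and small $\eps$, we deduce from \eqref{eq:H} that
\[
 RZ'\le-c_1\cH+2C_1R^2\eps^3F(h)^2=-c_1Z.
\]
Hence $Z(t)\le\mre^{-c_1t/R}\cH(0)$, which implies \eqref{eq:slaving}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
By Proposition~\ref{prop:signs}(b), for small $\delta$ we have $f_R\le-\frac14$ on $[1-2\delta,1)$ for all $R\le R_1$. By Proposition~\ref{prop:qs}(c), for small $\eps_0$,
\begin{equation}\label{eq:repel}
 hF(h)<0\quad\text{for }1-2\delta\le|h|\le1-\delta.
\end{equation}
In particular, the analytic function $f_{R,\eps}$ does not vanish identically, so it has finitely many zeros in $I$. At a zero, $(v_h,h)$ solves \eqref{eq:mono}. The rest of (a) is contained in Proposition~\ref{prop:qs}.

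For (b), we note that $d_0\le c_0+C\eps$. If $c_0$ and $\eps_0$ are small, then the assumption $\|\nabla y\|\le\eps^{1/2}$ holds initially, and \eqref{eq:slaving} improves it to $\|\nabla y\|\le\frac12\eps^{1/2}$. By continuity, \eqref{eq:slaving} holds on $[0,T_*)$. Together with \eqref{eq:tri} and \eqref{eq:y}, this gives \eqref{eq:law} on that interval. In particular,
\begin{equation}\label{eq:ode}
 |h'-F(h)|\le\tfrac12|F(h)|+e(t),\qquad\text{where}\quad e(t)=Cd_0\mre^{-ct/R},\quad \kappa:=\int_0^\infty e\rd t\le CRd_0.
\end{equation}
We record a consequence of \eqref{eq:ode}.

\smallskip
\noindent$(*)$ \emph{If $h$ crosses an interval on which $F\le0$ upwards during $[t_1,t_2]$, then the length of this interval is at most $\int_{t_1}^{t_2}e\rd t$. The same holds for downward crossings of intervals on which $F\ge0$.}
\smallskip

We choose $c_0$ and $\eps_0$ so small that $\kappa\le\delta/2$. Then \eqref{eq:repel} and $(*)$ show that $|h|\le1-\frac32\delta$ on $[0,T_*)$. Lemma~\ref{lem:local} and Proposition~\ref{prop:slaving} yield $T_*=\infty$, and (b) follows.

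For (c), suppose that $\liminf_{t\to\infty}h<\limsup_{t\to\infty}h$. Strictly between these values, there is an interval of positive length on which $F$ does not change sign. It is crossed infinitely often in both directions, which contradicts $(*)$ and $\kappa<\infty$. Hence $h(t)$ has a limit $h_\infty$. Since $h$ is bounded, \eqref{eq:ode} forces $F(h_\infty)=0$. By \eqref{eq:slaving}, $y(t)\to0$ in $\rV$, and therefore $v(t)=v_{h(t)}+y(t)\to v_{h_\infty}$.
\end{proof}

\section{The Segr\'e-Silberberg effect}\label{sec:SS}

It remains to combine the migration law with the sign of the lift near the midplane.

\begin{proof}[Proof of Theorem~\ref{thm:SS}]
By Proposition~\ref{prop:qs}(c), the map $R\mapsto f_R$ is continuous from $[0,1]$ into $\rC^1([-\frac12,\frac12])$. Thus Proposition~\ref{prop:signs} provides absolute constants $R_0\in(0,1]$ and $\alpha\in(0,\frac12)$ such that, for all $R\in[0,R_0]$,
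\[
 f_R'\ge\tfrac12f_0'(0)>0\quad\text{on }[-\alpha,\alpha],\qquad f_R\le-\tfrac14\quad\text{on }[1-\alpha,1).
\]
We have $f_{R,\eps}(0)=0$, and $f_{R,\eps}\to f_R$ in $\rC^1(I)$ uniformly in $R$. For small $\eps_0$, it follows that
\begin{equation}\label{eq:signF}
 F>0\quad\text{on }(0,\alpha],\qquad F<0\quad\text{on }[1-\alpha,1-\delta].
\end{equation}

For (a), we may assume $h_0>0$ by symmetry. The hypothesis and \eqref{eq:ode} give $\kappa<h_0$, and we also have $\kappa\le\delta/2<\alpha$. By $(*)$ and \eqref{eq:signF},
\[
 h(t)\ge\min\{h_0,\alpha\}-\kappa>0\quad\text{for all }t\ge0.
\]
Thus $h_\infty$ is a positive zero of $F$, and \eqref{eq:signF} shows that $\alpha<h_\infty<1-\alpha$.

For (b), consider the data $(v_{h_0},h_0)$ with $h_0>0$, for which $d_0=0$. As $h_0\to0$, they converge in $\rV\times\R$ to the steady motion along the midplane. By (a), each of these solutions tends to a height larger than $\alpha$. This proves instability.

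Finally, $F$ has finitely many zeros. By \eqref{eq:signF}, there is one, say $h_*\in(\alpha,1-\alpha)$, at which $F$ changes from positive to negative. Let $s>0$ be so small that $h_*$ is the only zero in $[h_*-2s,h_*+2s]\subset(\alpha,1-\alpha)$. If compatible data are sufficiently close to $(v_{h_*},h_*)$, then Theorem~\ref{thm:law}(b) applies, $|h_0-h_*|<s$ and $\kappa<s$. By $(*)$, we have $|h(t)-h_*|<2s$ for all $t$, and hence $h_\infty=h_*$. Estimate \eqref{eq:slaving} and the continuity of $h\mapsto v_h$ show that $\sup_t\|\nabla(v(t)-v_{h_*})\|$ tends to zero with $s$ and $d_0$. Together with Theorem~\ref{thm:law}(c), this proves asymptotic stability. The assertion for $-h_*$ follows by reflection.
\end{proof}

\end{document}
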